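# On the discrete series of semisimple symmetric spaces: multiplicity one and non-vanishing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete spectrum of $L^2(G/H)$ is multiplicity free for every symmetric space of a connected linear semisimple group $G$, including the exceptional spaces not covered by Bien's theorem. We also determine which modules in the Oshima–Matsuki description are non-zero. Together, these results classify the discrete series.

## 1. Introduction

Our purpose is to finish the classification of the discrete series of semisimple symmetric spaces. We show that no representation occurs twice in the known list of candidates, and we decide which candidates are zero.

Let $G$ be a connected linear semisimple Lie group, $\sigma$ an involution of $G$, and $H$ an open subgroup of $G^\sigma$. Let $\theta$ be a Cartan involution commuting with $\sigma$, and $K=G^\theta$. Real Lie algebras carry an index $0$, and the eigenspace decompositions are $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak h\oplus\mathfrak s$. By [FJ] and [OM], the discrete part $L^2_d(G/H)$ is non-zero exactly when $\mathfrak k_0\cap\mathfrak s_0$ contains a maximal abelian subspace $\mathfrak t_0$ of $\mathfrak s_0$. We assume this rank condition. For $H$ connected, one then has
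$$L^2_d(G/H)\simeq\widehat{\bigoplus}_{\lambda\in\mathcal P}V_\lambda .\tag{1.1}$$
Here $\mathcal P\subset i\mathfrak t_0^*$ is an explicit set of regular elements, and $V_\lambda$ is cohomologically induced in the fair range from a character of $L=Z_G(\mathfrak t_0)$. Outside the good range, (1.1) raises three questions; see the survey [BFS].

The first is whether the non-zero $V_\lambda$ are irreducible. Vogan proved that they are [V2].

The second is whether they are pairwise inequivalent. Bien proved this apart from finitely many exceptional spaces [Bi]. The $K$-spherical discrete series in split rank one are treated in [BKS], the case of abelian $L$ in [AHNS], and the relation with Arthur packets of classical groups in [MR2]. One difficulty is peculiar to the exceptional groups. For four complex pairs, the centre of $U(\mathfrak g)$ does not give all the invariant differential operators [He2], and the infinitesimal character need not determine the Weyl orbit of $\lambda$ (Remark 3.2).

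The third is which $V_\lambda$ are non-zero. Matsuki gave necessary conditions and announced their sufficiency [Ma]; we know of no published proof of sufficiency. Special cases are covered by [FO] for hyperbolic spaces, by [Ko] for Stiefel manifolds, and by the algorithm of [Tr] for $U(p,q)$.

We start from the argument by which Mœglin and Renard prove multiplicity one for the Arthur packets of unitary groups [MR1, §4]. They credit it to a suggestion of Trapa and to [V2]. A translation functor is an idempotent truncation $M\mapsto eM$ for a suitable algebra $\mathcal A$. If $U(\mathfrak g)$ maps onto $e\mathcal Ae$, the functor therefore keeps inequivalent modules inequivalent, unless it kills them. In [MR1], surjectivity comes from the normality of nilpotent orbit closures in type A. Normality fails for some of the orbits that occur here, so we translate one step at a time and prove surjectivity directly (Proposition 5.1).

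The proof has three stages. In the first, a comparison of $K$-types separates $V_\lambda$ from all the other terms of (1.1) whenever its bottom layer is non-empty. In the second, we locate the remaining parameters. They occur only for three families of Grassmannians and in types FII, EVII and EIX. The third stage treats these cases, by translation for the Grassmannians and by one additional $K$-type for $E_7$ and $E_8$.

To state the results, let $\Sigma$ be the root system of $\mathfrak t$ in $\mathfrak g$. We name its type as in Cartan's list [He1, Ch. X]. Let $\Sigma^+$ be the positive system defined by $\lambda$, and $\rho$ its half-sum with multiplicities. The first condition concerns all spaces.

**(A)** $\langle\lambda-\rho,\alpha\rangle\ge0$ for every simple root $\alpha$ with $\mathfrak g_\alpha\subset\mathfrak k$.

Let $\mathbb F=\mathbb R,\mathbb C$ or $\mathbb H$, of real dimension $d$. By a *Grassmannian* we mean a space locally isomorphic to
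$$U(p,q;\mathbb F)/U(r,s;\mathbb F)\times U(p-r,q-s;\mathbb F),$$
where $p'=p-2r\ge0$, $q'=q-2s\ge0$ and $N=p'+q'\ge1$, with $N\ge3$ if $\mathbb F=\mathbb R$. Then $\mathfrak t_0$ rotates $\ell=r+s$ definite planes. Let $\pm e_i$ be its weights on the $i$-th plane, and $\epsilon_i=\pm1$ the sign of that plane. We choose the numbering so that $\lambda=\sum\lambda_ie_i$ with $\lambda_1>\dots>\lambda_\ell>0$, and put $\kappa=dN/2+d-1$.

**(B)** For a Grassmannian, $-p'\le\epsilon_i+\dots+\epsilon_\ell\le q'$ whenever $\lambda_i<\kappa$.

In type EIX, $\Sigma$ is of type $F_4$. Number the simple roots along the diagram so that $\alpha_1,\alpha_2$ have squared length $2$ and $\alpha_3,\alpha_4$ have squared length $1$.

**(C)** In type EIX, it is not the case that $\mathfrak g_{\alpha_1}\subset\mathfrak k$, $\ \mathfrak g_{\alpha_2}+\mathfrak g_{\alpha_3}\subset\mathfrak p$ and $\langle\lambda,\alpha_i\rangle=1$ for $i=1,2,3$.

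**Theorem 1.1.** *The non-zero $V_\lambda$, $\lambda\in\mathcal P$, are pairwise inequivalent. Consequently, $L^2_d(G/H)$ is multiplicity free for every open subgroup $H$ of $G^\sigma$.*

**Theorem 1.2.** *Let $\lambda\in\mathcal P$. Then $V_\lambda\ne0$ if and only if (A), (B) and (C) hold on each irreducible factor of $G/H$.*

The proofs do not use [Bi] or [Ma]. What is new is Theorem 1.1 for the spaces left open in [Bi], and the proof of sufficiency in Theorem 1.2 for all spaces.

## 2. Parameters of the discrete series. Cohomological induction

### 2.1. The parameters

Passing to a finite cover only enlarges $L^2(G/H)$. We may therefore assume that $H$ is connected and that the complexification of $G$ is simply connected. Everything then decomposes as a product, and we assume that $G/H$ is irreducible.

The group $L$ is connected, and $\mathfrak l=\mathfrak t\oplus\mathfrak m$ with $\mathfrak m=\mathfrak l\cap\mathfrak h$. Linear forms on $\mathfrak t$ are extended by zero on $\mathfrak m$. Put
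$$m_\alpha^+=\dim\mathfrak g_\alpha\cap\mathfrak k,\quad m_\alpha^-=\dim\mathfrak g_\alpha\cap\mathfrak p,\quad m_\alpha=m_\alpha^++m_\alpha^-,\quad (x|\alpha)=\frac{\langle x,\alpha\rangle}{\langle\alpha,\alpha\rangle}.$$
We call $\alpha$ *compact* if $m^-_\alpha=0$, *noncompact* if $m_\alpha^+=0$, and *mixed* otherwise. The roots with $m_\alpha^+>0$ form the root system $\Sigma_c$ of $K/K\cap H$. We fix a positive system $\Sigma_c^+$.

The symmetric form $\mathrm{Kil}(X,\sigma Y)$ is non-degenerate on $\mathfrak g_\alpha\cap\mathfrak k$ and on $\mathfrak g_\alpha\cap\mathfrak p$. Hence $\mathfrak m\cap\mathfrak k$ acts on both spaces with trace zero. If $X\in\mathfrak g_\alpha$ is non-isotropic, then $X$, $\alpha^\vee$ and a multiple of $\sigma X$ form an $\mathfrak{sl}_2$-triple.

Let $\lambda\in i\mathfrak t_0^*$ be regular for $\Sigma$ and positive on $\Sigma_c^+$. Let $\mathfrak q=\mathfrak l\oplus\mathfrak u$ be the parabolic subalgebra defined by $\Sigma^+$, and put
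$$\rho_c=\tfrac12\sum_{\alpha\in\Sigma^+}m_\alpha^+\alpha,\qquad \mu=\lambda+\rho-2\rho_c .$$
Note that $\mathfrak u\cap\mathfrak k$ and $\rho_c$ do not depend on $\lambda$.

**Definition 2.1.** We call $\lambda$ *integral* if $\lambda-\rho$ is the differential of a character of $L$. We then put $V_\lambda=A_{\mathfrak q}(\lambda-\rho)$, in the notation of [KV]. The set $\mathcal P$ consists of the integral $\lambda$ for which the character $e^\mu$ of $L\cap K$ is trivial on $L\cap K\cap H$. We call $\lambda$ *degenerate* if $\mu$ is not dominant for $\Sigma_c^+$.

**Theorem 2.2** ([OM], [Sc], [V2]; see [MR2] for this formulation). *The decomposition (1.1) holds, and each $V_\lambda$ with $\lambda\in\mathcal P$ is irreducible or zero.*

For $\beta\in\Sigma_c$, the triple above shows that $\exp(\pi i\beta^\vee)\in H$. Hence
$$(\mu|\beta)\in\mathbb Z\qquad(\lambda\in\mathcal P,\ \beta\in\Sigma_c).\tag{2.1}$$

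### 2.2. Properties of the induced modules

In this subsection $\lambda$ is only assumed integral. The infinitesimal character of $V_\lambda$ is $\lambda+\rho_L$, where $\rho_L$ is a half-sum of positive roots of $\mathfrak l$.

Cohomological induction is always taken in degree $\dim\mathfrak u\cap\mathfrak k$. It can be performed in stages. In the good range it preserves irreducibility and non-vanishing. For a character in the fair range, the other degrees vanish ([V1], [KV]).

For an irreducible $K$-module $E$, let $\tau(E)$ be the weight of $\mathfrak t$ on $E^{\mathfrak u\cap\mathfrak k}$.

**Lemma 2.3.**

(i) *Every $K$-type $E$ of $V_\lambda$ satisfies $\tau(E)\in\mu+\mathbb N\Sigma^+$.*

(ii) *Let $\xi$ be either $0$ or a noncompact simple root of multiplicity one. If $\mu+\xi$ is dominant for $\Sigma_c^+$, then $V_\lambda$ has a $K$-type with $\tau(E)=\mu+\xi$.*

*Proof.* By the generalized Blattner formula [V1, Theorem 6.3.12], the multiplicity of $E$ is
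$$\sum_j(-1)^j\dim\mathrm{Hom}_{L\cap K}\big(H^j(\mathfrak u\cap\mathfrak k,E),\,S(\mathfrak u\cap\mathfrak p)\otimes\mathbb C_\mu\big).$$
Each weight of $\mathfrak t$ on $H^j$ is $\tau(E)$ minus a sum of at least $j$ elements of $\Sigma_c^+$. This gives (i).

For (ii), take $E$ of highest weight $\mu+\xi$. The term $j=0$ equals $1$. A non-zero term with $j>0$ would express $\xi$ as a sum of positive roots, at least one of them in $\Sigma_c$. This is impossible. ∎

**Lemma 2.4.** *Suppose $V_\lambda\ne0$. For $k\ge1$, let $F_k$ be the finite-dimensional module of highest weight $2k\rho$. Then $V_{\lambda+2k\rho}$ embeds in $V_\lambda\otimes F_k$. Moreover, $V_\lambda$ has a $K$-type $E$ such that $|\tau(E)-\lambda|$ is bounded by a constant depending only on $G/H$.*

*Proof.* By [KV, Lemma 8.39], $V_\lambda$ is a direct summand of $V_{\lambda+2k\rho}\otimes F_k^*$. Adjunction gives a non-zero map $V_{\lambda+2k\rho}\to V_\lambda\otimes F_k$. Its source is in the good range, hence irreducible, so the map is injective. For $k=1$, the source contains the $K$-type of highest weight $\mu+2\rho$. So $V_\lambda$ has a $K$-type whose highest weight differs from $\mu+2\rho$ by a weight of $F_1$. ∎

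**Lemma 2.5.** *If $V_\lambda\neq0$, then (A) holds.*

*Proof.* Let $\alpha$ be simple and compact. Then $\mathfrak g_{2\alpha}=[\mathfrak g_\alpha,\mathfrak g_\alpha]\subset\mathfrak k$. Induce first to the Levi subgroup whose roots are the multiples of $\alpha$. This step is Borel–Weil induction, and it gives zero unless $\langle\lambda-\rho,\alpha\rangle\ge0$. ∎

Let $Z$ be the variety of $K_{\mathbb C}$-conjugates of the opposite parabolic subalgebra $\bar{\mathfrak q}$, and $\mathcal L_\mu$ the homogeneous line bundle on $Z$ with fibre $\mathbb C_\mu$. The image of the proper map
$$\pi:K_{\mathbb C}\times_{\bar Q\cap K_{\mathbb C}}(\bar{\mathfrak u}\cap\mathfrak p)\longrightarrow\mathfrak p$$
is the closure of a single nilpotent orbit $\mathcal O$. For $x\in\mathcal O$, the fibre $Z_x=\pi^{-1}(x)$ is a smooth closed subvariety of $Z$.

**Lemma 2.6.** *$V_\lambda\ne0$ if and only if $\chi(Z_x,\mathcal L_\mu)\ne0$.*

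*Proof.* The module $V_\lambda$ is the space of sections of a twisted $\mathcal D$-module on $G_{\mathbb C}/\bar Q$, obtained by direct image from $Z$. Its higher cohomology groups are the other derived functor modules [Os], so they vanish. The order filtration has as graded sheaf the pull-back of $\mathcal L_\mu$ to the conormal bundle of $Z$, which is the source of $\pi$. The spectral sequence of this filtration gives
$$[\mathrm{gr}\,V_\lambda]=\sum_j(-1)^j[R^j\pi_*\mathcal L_\mu]$$
in the Grothendieck group of coherent sheaves supported on $\bar{\mathcal O}$. Thus $\chi(Z_x,\mathcal L_\mu)$ is the multiplicity of $\bar{\mathcal O}$ in the associated cycle of $V_\lambda$. This is Chang's formula [Ch], and it proves one implication.

For large $k$ we have $\chi(Z_x,\mathcal L_{\mu+2k\rho})>0$, by ampleness. If $V_\lambda\neq0$, Lemma 2.4 then shows that its associated variety contains $\mathcal O$. This proves the other implication. ∎

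## 3. Non-degenerate parameters

Objects attached to a second parameter $\lambda'$ are marked with a prime.

**Proposition 3.1.** *Let $\lambda,\lambda'\in\mathcal P$ with $V_\lambda\simeq V_{\lambda'}\ne0$. Then $|\lambda|=|\lambda'|$. If $V_{\lambda'}$ has a $K$-type with $\tau(E)=\mu'+\xi$, then*
$$\lambda'+\xi=\lambda+\delta,\qquad\delta\in\sum_{\gamma\in\Sigma^+\setminus\Sigma'^+}m_\gamma\gamma+\mathbb N\Sigma^+ .\tag{3.1}$$
*If one of the two parameters is non-degenerate, then $\lambda=\lambda'$.*

*Proof.* The Casimir eigenvalue gives $|\lambda|=|\lambda'|$. Formula (3.1) is Lemma 2.3(i), because $\mu-\mu'=\lambda-\lambda'+\rho-\rho'$.

If $\lambda'$ is non-degenerate, Lemma 2.3(ii) allows $\xi=0$. Taking norms in (3.1) gives $2\langle\lambda,\delta\rangle+|\delta|^2=0$. Since $\langle\lambda,\delta\rangle\ge0$, we get $\delta=0$. ∎

**Remark 3.2.** We did not assume that $\lambda$ and $\lambda'$ are conjugate under the Weyl group of $\Sigma$, and this matters. For $(\mathfrak e_6,\mathfrak f_4)$, the system $\Sigma$ is of type $A_2$. Take the two weights for which $(\lambda|\alpha)$ equals $(4,1)$ and $(1,4)$ on the simple roots. They are not conjugate. Yet in both cases $\lambda+\rho_L$ is conjugate to the weight of $E_6$ with label $0$ at the branch node and $1$ elsewhere.

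## 4. Location of the degenerate parameters

**Lemma 4.1.** *In types EIII, EIV, EVII and EIX, a root of multiplicity $8$ has $m^+\in\{0,4,8\}$. In type EIII, a root of multiplicity $6$ has $m^+\ne5$.*

*Proof.* Let $\alpha$ be mixed, and let $\gamma$ be a root with $\langle\gamma,\alpha^\vee\rangle=-1$. For a non-isotropic $X\in\mathfrak g_\alpha$, the map $\mathrm{ad}\,X:\mathfrak g_\gamma\to\mathfrak g_{\gamma+\alpha}$ is bijective. Taking $X$ in $\mathfrak k$ and then in $\mathfrak p$ gives $m_\gamma^+=m^+_{\gamma+\alpha}=m_\gamma^-$.

If $\alpha$ and $\gamma$ span a system $A_2$, we may now exchange their roles, and we get $m_\alpha^+=m_\alpha^-$. This settles EIV, EVII and EIX.

In type EIII, the roots $e_1\pm e_2$, $e_i$, $2e_i$ have multiplicities $6,8,1$. If a root $\alpha$ of multiplicity $6$ is mixed, then $m^+_{e_1}=m^+_{e_2}=4$. No irreducible system of rank two in Cartan's list has both multiplicities $4$ and $5$. Applying this to $\Sigma_c$ gives $m_\alpha^+\ne5$.

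If $\alpha$ is not mixed, $\theta$ is a scalar on $\mathfrak g_\alpha$. It is therefore trivial on $[\mathfrak m,\mathfrak m]=\mathfrak{sl}_4$, which acts faithfully there. So $\mathfrak g_{e_i}\cap\mathfrak k$ is an $\mathfrak{sl}_4$-submodule of $\mathfrak g_{e_i}=\mathbb C^4\oplus(\mathbb C^4)^*$. ∎

In type EVII, $\Sigma$ is of type $C_3$. We call its simple roots $\alpha_2,\alpha_3,\alpha_4$, normalized as in type EIX. In both types the long and short roots have multiplicities $1$ and $8$. Hence $\langle\rho,\alpha_i\rangle=1,1,4,4$ for $i=1,2,3,4$.

In these two types $L$ contains a compact Cartan subgroup of $G$, so $\lambda-\rho$ is a weight of $\mathfrak g$. The roots of $\mathfrak g$ have squared length $2$. It follows that the numbers $a_i=\langle\lambda,\alpha_i\rangle$ are positive integers.

**Proposition 4.2.** *Let $\lambda\in\mathcal P$ be degenerate and satisfy (A). Then one of the following holds.*

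(I) *$G/H$ is a Grassmannian.*

(II) *The type is FII, $\Sigma_c$ is non-empty, and the simple root $\beta$ has $m_\beta^->0$.*

(III) *The type is EVII or EIX, the roots $\alpha_2,\alpha_3$ are noncompact, and $a_2=a_3=1$.*

*Proof.* Let $\beta\in\Sigma^+$ be indivisible, with $\beta$ or $2\beta$ simple in $\Sigma_c^+$. Then
$$(\mu|\beta)=(\lambda+\rho|\beta)-m_\beta^+-2m_{2\beta}^+ .\tag{4.1}$$
If $\beta^\vee=\sum k_\alpha\alpha^\vee$ is the expansion in simple coroots, then
$$(\rho|\beta)=\sum k_\alpha\big(\tfrac12m_\alpha+m_{2\alpha}\big)\ \ge\ \tfrac12m_\beta+m_{2\beta}.\tag{4.2}$$
The inequality holds because $\beta$ is Weyl-conjugate to a simple root in its support.

Choose such a $\beta$ with $(\mu|\beta)<0$. By (2.1), $(\mu|\beta)\le-1$, and $(\mu|\beta)\le-2$ if $m^+_{2\beta}>0$. The root $\beta$ is not both simple and compact, since (4.1) would then read $(\mu|\beta)=(\lambda-\rho|\beta)$, contrary to (A). We go through Cartan's list.

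*First case: $\beta$ is a shortest root in type BDI with $m_\beta\ge3$, or in type AIII, CII or FII with $m_{2\beta}>0$.* Type FII has rank one and gives (II).

In the classical types, $\sigma$ comes from an involution of the standard representation with eigenspaces of different dimensions. By [Be] and the rank condition, the real forms $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$, $\mathfrak{sp}(p,q)$ give (I). For $\mathfrak{so}^*(2n)$ and $\mathfrak{sl}(n,\mathbb H)$, the rank of $K/K\cap H$ is half that of $G/H$, so the rank condition fails. For $\mathfrak{sl}(n,\mathbb R)$ and $\mathfrak{sp}(2n,\mathbb R)$, we have $m_\beta^+=\frac12m_\beta$, and $(m_{2\beta}^+,m_{2\beta})$ is $(0,1)$ or $(1,3)$. Then (4.1) and (4.2) give $(\mu|\beta)>0$, a contradiction.

*Second case: the other roots with $m_{2\beta}>0$.* The type is DIII or EIII, and $m_{2\beta}=1$. So (4.1) gives $(\rho|\beta)<m_\beta^+$. A non-simple $\beta$ has $(\rho|\beta)\ge7$, respectively $11$, while $m_\beta=4$, respectively $8$. Hence $\beta$ is simple, and therefore not compact. We get $3<m_\beta^+<4$ in type DIII, which is absurd. We get $5<m_\beta^+<8$ in type EIII, which contradicts Lemma 4.1.

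*Third case: the other roots with $m_{2\beta}=0$.* Now
$$\tfrac12m_\beta\le(\rho|\beta)<m_\beta^+-1.\tag{4.3}$$
In particular $m_\beta^+-m_\beta^->2$, and so $m_\beta\in\{3,4,6,8\}$.

Suppose $m_\beta\le4$, so that the type is AII, CII, DIII or EVI. Then $\beta$ is compact, hence not simple. Besides one contribution $\frac12m_\beta$, the sum (4.2) contains a further contribution of at least $1$. Indeed, a simple root of multiplicity one is longer than $\beta$ in these types, so its coefficient $k_\alpha$ is even. Thus $(\rho|\beta)\ge\frac12m_\beta+1\ge m_\beta-1$, contrary to (4.3).

Suppose $m_\beta=6$. The non-simple root has $(\rho|\beta)=8$. So $\beta$ is simple and $m_\beta^+=5$, which Lemma 4.1 excludes.

Suppose $m_\beta=8$. By Lemma 4.1, $\beta$ is compact, hence not simple. In type EIV this gives $(\rho|\beta)=8$, contrary to (4.3). In types EVII and EIX, (4.1) gives $\langle\lambda+\rho,\beta\rangle\le7$. A non-simple short root involves $\alpha_3$ and at least one of $\alpha_2,\alpha_4$. Hence $\beta=\alpha_2+\alpha_3$ and $a_2=a_3=1$.

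Bracketing with the line $\mathfrak g_{\alpha_2}$ maps $\mathfrak g_{\alpha_3}$ bijectively onto $\mathfrak g_\beta$. So $\alpha_2$ and $\alpha_3$ are both compact or both noncompact. Since $a_3<4$, condition (A) excludes the former. This is (III). ∎

## 5. The Grassmannians

### 5.1. Realization

The roots $e_i\pm e_j$, $e_i$, $2e_i$ have multiplicities $d$, $dN$, $d-1$. The root $e_i\pm e_j$ is compact if $\epsilon_i=\epsilon_j$, and noncompact otherwise. The root $2e_i$ is compact, and $m_{e_i}^+-m_{e_i}^-=d\epsilon_i(p'-q')$. Hence $\rho_i=\kappa+d(\ell-i)$ and
$$\mu_i=\lambda_i-(d-1)-\tfrac d2\,\epsilon_i\Big(p'-q'+2\sum_{j>i}\epsilon_j\Big).\tag{5.1}$$

For $\mathbb F=\mathbb C$ we extend the modules to $U(p,q)$, with trivial central character. Up to a covering, $L=J_1\times\dots\times J_\ell\times U(p',q';\mathbb F)$. The infinitesimal character of $V_\lambda$ consists of that of the trivial representation of $U(p',q';\mathbb F)$, together with the *free coordinates* in the following table.

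| $\mathbb F$ | $J_i$ | free coordinates | $\kappa$ | integrality |
|---|---|---|---|---|
| $\mathbb R$ | $U(1)$ | $\lambda_i$ | $N/2$ | $\lambda_i-\kappa\in\mathbb Z$ |
| $\mathbb C$ | $U(1)^2$ | $\pm\lambda_i/2$ | $N+1$ | $\lambda_i-\kappa\in2\mathbb Z$ |
| $\mathbb H$ | $U(2)$ | $(\lambda_i\pm1)/2$ | $2N+3$ | $\lambda_i-\kappa\in2\mathbb Z$ |

Let $F=F^+\oplus F^-$ be the standard complex representation, decomposed according to the signature. Thus $\mathfrak g$ is $\mathfrak{so}(F)$, $\mathfrak{gl}(F)$ or $\mathfrak{sp}(F)$.

### 5.2. Translation by the standard representation

Normalize the Casimir element $C$ so that the usual coordinates are orthonormal. For a Harish-Chandra module $X$, put
$$y_X=\tfrac12\big(C_{X\otimes F}-C_X\otimes1\big)\in\mathrm{End}(X\otimes F).$$
Let $\mathcal T_zX$ be the generalized eigenspace of $y_X$ for the eigenvalue $z$.

**Proposition 5.1.** *Let $X_1,X_2$ be irreducible, let $z<-\frac12$, and put $Y_i=\mathcal T_zX_i$. Suppose that, for $i=1,2$, the operator $y_{X_i}$ is the scalar $z$ on $Y_i$, and $\mathcal T_zY_i=0$. Then each $Y_i$ is irreducible or zero. If $Y_1\simeq Y_2\ne0$, then $X_1\simeq X_2$.*

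*Proof.* Put $X=X_1\oplus X_2$ and $Y=Y_1\oplus Y_2$. Let $\mathcal A$ be the image of $U(\mathfrak g)\otimes\mathrm{End}\,F$ in $\mathrm{End}(X\otimes F)$. The projection $e$ onto $Y$ is a polynomial in $y_X$, so it belongs to $\mathcal A$.

The $X_i\otimes F$ are simple $\mathcal A$-modules, and they are isomorphic only if the $X_i$ are. The functor $M\mapsto eM$ takes simple $\mathcal A$-modules to simple $e\mathcal Ae$-modules or to zero. It is injective on the isomorphism classes that it does not kill. As in [MR1], it therefore suffices to show that $e\mathcal Ae$ equals the image $\bar U$ of $U(\mathfrak g)$ in $\mathrm{End}\,Y$.

The algebra $\mathcal A$ is spanned by the products $\Delta(u)(1\otimes A)$, where $\Delta$ is the diagonal action, and $e$ commutes with $\Delta(u)$. So we need only prove that $e(1\otimes E_{ab})e\in\bar U$ for the matrix units $E_{ab}$.

Let $P=\sum E_{ab}\otimes E_{ba}$ be the flip of $F\otimes F$. For $\mathfrak{gl}(F)$, put $P'=0$. Otherwise, let $\dagger$ denote the adjoint for the invariant form on $F$, always applied in the last tensor factor, and put $P'=P^\dagger$. The image of $P'$ is then the invariant line. We have $P'P=\eta P'$, with $\eta=1$ for $\mathfrak{so}(F)$ and $\eta=-1$ for $\mathfrak{sp}(F)$. In all cases, the split Casimir element $\Omega$ acts on $F\otimes F$ as $P-P'$.

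Number the factors of $X\otimes F\otimes F$ by $0,1,2$. With $h=\frac12C_F$, put
$$y_1=y_X\otimes1=\Omega_{01}+h,\qquad y_2=y_{X\otimes F}=\Omega_{02}+P-P'+h .$$
These operators satisfy the relations of [Na]:
$$y_2P=Py_1+1-\eta P',\qquad(y_1+y_2)P'=0 .$$
The first follows from $\Omega_{02}P=P\Omega_{01}$. The second holds because $2(y_1+y_2)=C_{X\otimes F\otimes F}-C_X$.

Compress these relations by $e\otimes1$, which commutes with $y_1$ and $y_2$. Write $S,S'\in\mathrm{End}\,Y\otimes\mathrm{End}\,F$ for the compressions of $P,P'$. We obtain
$$(y_Y-z)S=1-\eta S',\qquad(y_Y+z)S'=0 .$$
Since $\mathcal T_zY=0$, the inverse $R=(y_Y-z)^{-1}$ exists and is a polynomial in $y_Y$. Thus $R\in\bar U\otimes\mathrm{End}\,F$, and
$$S=R+\frac{\eta}{2z}S'.$$
For $\mathfrak{gl}(F)$, this says $S=R$. Otherwise $S'=S^\dagger$. Applying $\dagger$ and eliminating $S'$ gives
$$\Big(1-\frac1{4z^2}\Big)S=R+\frac\eta{2z}R^\dagger .$$
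In either case $S\in\bar U\otimes\mathrm{End}\,F$. Since $S=\sum e(1\otimes E_{ab})e\otimes E_{ba}$, the proof is complete. ∎

### 5.3. Inequivalence

**Proposition 5.2.** *For a Grassmannian, if $\lambda,\lambda'\in\mathcal P$ and $V_\lambda\simeq V_{\lambda'}\ne0$, then $\lambda=\lambda'$.*

*Proof.* By the table, the infinitesimal character determines $\lambda_1,\dots,\lambda_\ell$. So $\lambda'=w\lambda$ for some $w$ in the Weyl group of $\Sigma$. Put
$$\omega=\sum(\ell+1-i)e_i\quad(\mathbb F=\mathbb R,\mathbb C),\qquad\omega=\sum(\ell-i)e_i\quad(\mathbb F=\mathbb H).$$
For $T$ large and sufficiently divisible, $\lambda+T\omega$ and $\lambda'+Tw\omega$ belong to $\mathcal P$.

*First step: a chain of modules.* We pass from $\lambda$ to $\lambda+T\omega$ by raising $\lambda_1$ to its final value, then $\lambda_2$, and so on. Each move changes one free coordinate by one unit.

- For $\mathbb R$, a move is $x\to x+1$.
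- For $\mathbb C$, we alternate the moves $x\to x+1$ and $-x\to-x-1$.
- For $\mathbb H$, we use $(x,x-1)\to(x+1,x-1)\to(x+1,x)$.

Each stage defines an irreducible finite-dimensional $L$-module, which we induce from $\mathfrak q$.

In a move $x\to x+1$, we have $x>0$, and $x+1$ is not a free coordinate before the move. For $\mathbb H$, positivity holds because $\lambda_\ell$ stays fixed and the other $\lambda_i$ are at least $3$. Let $Y$ be the induced module before the move and $X$ the one after it. Put $z=-x-\frac12$.

Let $W$ be the $L$-module at some stage. The tensor product of its induced module with $F$ is the derived functor of a module filtered by generalized Verma modules, one for each $L$-constituent of $W\otimes F$ [V1, §7.2]. The corresponding eigenvalues of $y$ are:

- $\frac12-v$, when a free coordinate $v$ is lowered;
- $\frac12+v$, when a free coordinate $v$ is raised;
- a non-negative number, for the standard representation of $U(p',q';\mathbb F)$.

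For $\mathbb R$ and $\mathbb H$, eigenvalues of the second kind are positive. For $\mathbb C$ we use $F^*$ instead of $F$, and they do not occur. So the eigenvalue $z$ arises only by lowering a free coordinate equal to $x+1$. There is exactly one such constituent for $X$, and none for $Y$. Hence $\mathcal T_zX=Y$, the operator $y_X$ is scalar on it, and $\mathcal T_zY=0$. The moves $-x\to-x-1$ are treated symmetrically, using $F$.

*Second step: comparison of the two chains.* The same construction applies to $\lambda'$, with the same values of $z$. All modules in both chains are non-zero, because they translate to $V_\lambda$ or $V_{\lambda'}$. The two top modules are irreducible by Theorem 2.2. Going down the chains, Proposition 5.1 shows that all the modules are irreducible. Going up, it gives
$$V_{\lambda+T\omega}\simeq V_{\lambda'+Tw\omega}\neq0 .$$

*Third step: large $T$.* By Lemma 2.4, this module has a $K$-type with $\tau(E)=Tw\omega+O(1)$. By Lemma 2.3(i), $\langle\tau(E),\omega\rangle\ge T|\omega|^2+O(1)$. Letting $T$ grow gives $\langle w\omega,\omega\rangle\ge|\omega|^2$, so $w\omega=\omega$.

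For $\mathbb R$ and $\mathbb C$, this forces $w=1$. For $\mathbb H$, the only other possibility is the reflection in $e_\ell$. It is excluded because $\lambda$ and $\lambda'$ are both positive on $2e_\ell\in\Sigma_c^+$. ∎

### 5.4. Non-vanishing

**Proposition 5.3.** *For a Grassmannian and $\lambda$ integral, $V_\lambda\ne0$ if and only if (A) and (B) hold.*

*Proof. First step: necessity.* Condition (A) is Lemma 2.5. Suppose that (B) fails, and let $i$ be the largest index at which it does. By symmetry we may assume that $\epsilon_i+\dots+\epsilon_\ell=q'+1$.

Induce first to the group $U(p_1,q_1;\mathbb F)$ formed from $U(p',q';\mathbb F)$ and the planes $i,\dots,\ell$. Here $p_1-q_1=N+2$, so the minimal Levi subgroup has a compact factor $U(N+2;\mathbb F)$. By the subquotient theorem, the infinitesimal character of a non-zero module includes that of a finite-dimensional representation of this factor.

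Its eigenvalues on the standard representation must therefore span an interval of length at least $N$, $N+1$ or $2N+4$, for $\mathbb F=\mathbb R,\mathbb C,\mathbb H$ respectively. Since $\lambda_i<\kappa$, the table gives a strictly smaller length. So the intermediate module is zero, and $V_\lambda=0$.

From now on we assume (A) and (B). In the next three steps we also assume $\lambda_1<\kappa$, so that the inequalities in (B) hold for every $i$.

*Second step: an element of maximal rank.* Put $k=2$ for $\mathbb H$, and $k=1$ otherwise. The variety $Z$ consists of the flags
$$0=A_0\subset\dots\subset A_\ell\subset B_\ell\subset\dots\subset B_0=F$$
of subspaces graded by $F^+\oplus F^-$, such that $A_i/A_{i-1}$ and $B_{i-1}/B_i$ have dimension $k$ and sign $\epsilon_i$. For $\mathbb R$ and $\mathbb H$, we also require $B_i=A_i^\perp$. For $\mathbb R$, we have replaced $K_{\mathbb C}$ by $O(F^+)\times O(F^-)$ in this description. This only multiplies $\chi(Z_x,\mathcal L_\mu)$ by $1$ or $2$.

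If a flag belongs to $Z_x$, then $xB_\ell\subset A_\ell$. So $x$ has rank at most $2k\ell$, and equality implies
$$xB_\ell=A_\ell,\qquad\ker x\subset B_\ell .\tag{5.2}$$

We show that equality holds on $\mathcal O$. Start with $N$ empty rows, $p'$ of sign $+$ and $q'$ of sign $-$. For $i=\ell,\dots,1$, put $i$ into a row of current sign $-\epsilon_i$, and change the sign of that row. After this, the numbers of rows of the two signs are $p'+\sum_{j\ge i}\epsilon_j$ and $q'-\sum_{j\ge i}\epsilon_j$. So (B) says that the process can be completed.

A row containing $i_1<\dots<i_t$ gives $k$ Jordan blocks of size $2t+1$. They run through the weights $e_{i_1},\dots,e_{i_t},0,-e_{i_t},\dots,-e_{i_1}$, with alternating signs. The sum of all these blocks lies in $\bar{\mathfrak u}\cap\mathfrak p$ and has rank $2k\ell$.

*Third step: enlarging the group.* Choose $\tilde p'>p'$ and $\tilde q'>q'$ such that $\epsilon_\ell(\tilde q'-\tilde p')$ equals $1$ if $\mathbb F=\mathbb H$ or $N$ is odd, and $0$ otherwise. The same $\lambda_i$ and $\epsilon_i$ define an integral element for the larger Grassmannian. Its standard representation is $\tilde F=F\oplus F_0$, and we mark its data with a tilde.

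We claim that $\tilde\mu$ is dominant. A simple root of $\tilde\Sigma_c^+$ has the form $e_i-e_j$ or $e_i$. For $e_i-e_j$, the expression (4.1) is positive if $j-i\ge2$, and is non-negative by (A) if $j=i+1$. For $e_i$, it equals
$$\lambda_i+d(\ell-i)-(d-1)+\tfrac d2\epsilon_i(\tilde q'-\tilde p').$$
This is non-negative, because $\lambda_i>0$, with $\lambda_i\ge1$ when $d>1$. By Lemma 2.3(ii), $\tilde V_\lambda\ne0$.

*Fourth step: comparison of the fibres.* Let $x\in\mathcal O$ and $\tilde x=x\oplus0$. Adding $F_0$ to each $B_i$ embeds $Z$ in $\tilde Z$. By (5.2), a flag in $\tilde Z_{\tilde x}$ has $A_\ell\subset F$ and $B_\ell\supset F_0$. Hence $\tilde Z_{\tilde x}=Z_x$ as sets.

We check that $\tilde x\in\tilde{\mathcal O}$. It lies in the closure, so we can take $x_1\in\tilde{\mathcal O}$ close to it. The two elements have the same rank, so their graded kernels and images are close. After conjugation by $\tilde K_{\mathbb C}$, we may assume that $x_1$ kills $F_0$ and has image in $F$. By (5.2), its flags then lie in $Z$, and so $x_1\in\bar{\mathcal O}\oplus0$. Thus $x_1$ lies in the closure of the orbit of $\tilde x$, and the two orbits coincide.

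By (5.1), $\tilde\mu-\mu$ is a multiple of $\sum\epsilon_ie_i$. The corresponding Chern class is a multiple of
$$c_1(A_\ell^+)+c_1(B_\ell^+)-c_1(A_\ell^-)-c_1(B_\ell^-).$$
On $Z_x$, the element $x$ maps $B_\ell^\pm$ onto $A_\ell^\mp$ with constant kernel, by (5.2). So this class vanishes, and Riemann–Roch gives
$$\chi(Z_x,\mathcal L_\mu)=\chi(\tilde Z_{\tilde x},\mathcal L_{\tilde\mu}).$$
Lemma 2.6, applied to both groups, shows that $V_\lambda\ne0$.

*Fifth step: the general case.* Let $V_0$ be the module formed from $U(p',q';\mathbb F)$ and the indices with $\lambda_i<\kappa$. It is non-zero by the preceding steps; if there are no such indices, it is the trivial module. For $\mathbb R$ and $\mathbb C$, the table shows that $V_\lambda$ is induced in the good range from the outer product of a character and $V_0$. So $V_\lambda\ne0$.

For $\mathbb H$, use the Borel–Weil theorem to replace each $U(2)$ by its torus. The free coordinates form a weakly decreasing sequence of integers. By (A), two equal neighbours come from planes of opposite signs. Collect the coordinates greater than $N$ into a Levi factor $U(a,b)$. Then $V_\lambda$ is induced in the good range from an outer product $\Pi\boxtimes V_1$.

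Here $\Pi$ is a limit of discrete series of $U(a,b)$ with no singular compact simple root, so $\Pi\ne0$ [KV, Ch. XI]. The module $V_0$ either equals $V_1$ or, when some $\lambda_i$ is $2N+1$, is induced from the outer product of a character and $V_1$. Hence $V_1\ne0$, and $V_\lambda\ne0$. ∎

## 6. The exceptional spaces and end of the proof

**Proposition 6.1.** *In case (II) of Proposition 4.2, $V_\lambda$ is non-zero and is not isomorphic to any other $V_{\lambda'}$, $\lambda'\in\mathcal P$.*

*Proof.* The rank is one and $\Sigma_c^+\ne\emptyset$, so $|\lambda|$ determines $\lambda$.

Take a non-isotropic $x\in\mathfrak g_{-\beta}\cap\mathfrak p$. The semisimple element of its triple is $-\beta^\vee$, so $x$ is even, with Jacobson–Morozov parabolic $\bar{\mathfrak q}$. Hence $G_{\mathbb C}\cdot x$ is dense in $G_{\mathbb C}\cdot\bar{\mathfrak u}$, and each of its elements lies in the nilradical of exactly one conjugate of $\bar{\mathfrak q}$. Since $x\in\bar{\mathcal O}$, we have $\mathcal O\subset G_{\mathbb C}\cdot x$. The fibre in Lemma 2.6 is therefore a point, and $V_\lambda\ne0$. ∎

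**Proposition 6.2.** *Let $\lambda\in\mathcal P$ satisfy (A) and (III). If (C) fails, then $V_\lambda=0$. Otherwise $V_\lambda$ has a $K$-type with $\tau(E)=\mu+\alpha_2$.*

*Proof.* Suppose that (C) fails. The involution $\theta$ is a scalar on $\mathfrak g_{\alpha_3}$, so it is trivial on $\mathfrak m=\mathfrak{so}_8$. The Levi subgroup with simple roots $\alpha_1,\alpha_2,\alpha_3$ therefore has derived algebra $\mathfrak{so}(12,2)$. The module induced to it has infinitesimal character $(3,2,1,3,2,1,0)$. Every finite-dimensional representation of $\mathfrak{so}(10)$ has an infinitesimal character with a coordinate at least $4$. So this module is zero, as in the first step of Proposition 5.3.

Suppose that (C) holds. By Lemma 2.3(ii), it suffices to show that $\mu+\alpha_2$ is dominant. The weight $\zeta=\lambda+\alpha_2+\rho$ has inner products $a_1,4,4,a_4+4$ with $\alpha_1,\dots,\alpha_4$. Let $\beta$ be a simple root of $\Sigma_c^+$. By (4.1), we need $\langle\zeta,\beta\rangle\ge2$ if $\beta$ is long, and $\langle\zeta,\beta\rangle\ge m_\beta^+$ if $\beta$ is short.

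For long $\beta$, failure would require $\beta=\alpha_1$ and $a_1=1$, which (C) excludes. For short $\beta$ not simple in $\Sigma^+$, we have $\langle\zeta,\beta\rangle\ge8$. The root $\alpha_3$ is not in $\Sigma_c$. For $\beta=\alpha_4$, either $m^+_\beta\le4$, or $\beta$ is compact and $a_4\ge4$ by (A). ∎

**Proposition 6.3.** *If $\lambda,\lambda'\in\mathcal P$ both satisfy (III) and $V_\lambda\simeq V_{\lambda'}\ne0$, then $\lambda=\lambda'$.*

*Proof.* By Lemma 2.5 and Proposition 6.2, formula (3.1) applies with $\xi=\alpha_2'$. Since $|\lambda'+\alpha_2'|^2=|\lambda|^2+4$, we obtain
$$2\langle\lambda,\delta\rangle+|\delta|^2=4 .$$
The $a_i$ are positive integers, so $\langle\lambda,\delta\rangle=1$ and $\delta$ is a long simple root.

The weight $\lambda+\delta=\lambda'+\alpha_2'$ is orthogonal to the short root $\alpha_3'$. If $\delta=\alpha_1$, its inner products with the simple roots would be $3,0,1,a_4$, and it would be orthogonal to no short root. So $\delta=\alpha_2$.

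By (3.1), the set $\Sigma^+\setminus\Sigma'^+$ is either empty or equal to $\{\alpha_2\}$. In the second case $\alpha_2'=-\alpha_2$, so $\lambda'=\lambda+2\alpha_2$ is positive on $\alpha_2$, a contradiction. Hence $\alpha_2'=\alpha_2$ and $\lambda'=\lambda$. ∎

*Proof of Theorem 1.1.* Suppose $V_\lambda\simeq V_{\lambda'}\ne0$. Both parameters satisfy (A), by Lemma 2.5. If one of them is non-degenerate, they are equal by Proposition 3.1. Otherwise Proposition 4.2 applies to both, and they are equal by Proposition 5.2, 6.1 or 6.3. Theorem 2.2 now gives multiplicity one for connected $H$. The general case follows from the reduction in §2.1. ∎

*Proof of Theorem 1.2.* Conditions (A), (B) and (C) are necessary by Lemma 2.5, Proposition 5.3 and Proposition 6.2 respectively. Conversely, suppose that they hold. If $\lambda$ is non-degenerate, then $V_\lambda\ne0$ by Lemma 2.3(ii). Otherwise we are in one of the three cases of Proposition 4.2, and $V_\lambda\ne0$ by Proposition 5.3, 6.1 or 6.2. ∎
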